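# On the Lee–Yang property of vector ferromagnets with any number of components

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper concerns the zeros of the partition function of a ferromagnet whose spins are vectors of $\mathbb R^m$. The Lee–Yang theorem, which confines these zeros to imaginary values of the magnetic field, has been known for $m\le 3$ since the 1970s. Its extension to isotropic models with $m\ge4$ is a long-standing open problem. We prove it for every $m$ and every finite graph, for unit spins and for $|\varphi|^4$ fields. The proof writes the partition function as the mean of a function of a shifted $\chi^2$ process, that is, of a sum of squares of $m$ independent Gaussian copies. We then show that averaging over all the copies at once preserves the polynomials that have no zeros in the tube over the light cone. As consequences, the free energy of the $O(m)$ model is analytic at every nonzero real field, and a class of noncentral $\chi^2$ processes has a likelihood that is log-concave in the noncentrality.

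## 1 Introduction

Statistical mechanics, Euclidean field theory and directional statistics all use random vectors that sit at the sites of a graph and tend to align with their neighbours. The standard example is the $O(m)$ ferromagnet, in which each site carries a unit vector of $\mathbb R^m$. For $m=1$, Lee and Yang (1952) proved that its partition function vanishes only at purely imaginary fields. Their theorem rules out phase transitions at nonzero field. It also yields moment inequalities (Newman, 1975) and decay of correlations (Fröhlich and Rodriguez, 2017).

The scalar case is well understood (Simon and Griffiths, 1973; Newman, 1974). Much less is known for vector spins.

One approach passes through quantum systems. The theorem holds for quantum Heisenberg ferromagnets (Asano, 1970; Suzuki and Fisher, 1971), and the classical limit gives $m=2$ and $m=3$ (Dunlop and Newman, 1975; Dunlop, 1979). This route is tied to the three components of angular momentum.

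A second approach is due to Lieb and Sokal (1981), who treat the interaction as a differential operator that preserves zero-free regions. They obtain very general theorems for $m=1,2$. For $m\ge3$ they need the coupling in the direction of the field to dominate the *sum* of the absolute values of the other $m-1$ couplings. This excludes the isotropic model, which they left open for $m\ge4$.

There are also results for special graphs, such as chains with an even number of components (Kozitsky, 2026). To our knowledge, the isotropic theorem on general graphs has not been proved for any $m\ge4$.

In this paper we use a Gaussian representation that resembles the construction of Bevilacqua, Caamaño-Carrillo and Gaetan (2020). They obtain dependent non-Gaussian models by transforming the sum of squares of $m$ independent copies of a Gaussian process, and they derive properties of the result from the Gaussian parent. Here the partition function turns out to be the mean of a transformed and shifted $\chi^2$ process. The question then becomes how Gaussian averaging moves the zeros of a polynomial in $m$ variables.

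We answer that question by a maximum principle, and obtain the Lee–Yang theorem for all $m$. The fields may be complex and site dependent. The coupling in the field direction need only dominate the *largest* of the other couplings.

Several ingredients are classical. In one variable, the effect of Gaussian averaging on zeros goes back to Pólya (1927) and de Bruijn (1950). Kac (1974) combined a lemma of Pólya with a Gaussian representation to treat the Ising model. Tubes over the light cone appear in Dunlop (1979) and Lieb and Sokal (1981). We also use two devices from the theory of hyperbolic polynomials, due to Gårding (1951) and Nuij (1968). The new steps are Propositions 3 and 4.

Section 2 introduces the model and its Gaussian representation. Section 3 contains the theorem, and Section 4 two of its consequences. Section 5 gives explicit examples, and Section 6 says what remains open. The supporting propositions are proved in the Appendix.

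## 2 Scaled $\chi^2$ processes and vector spins

### 2.1 Definition

Let $Z_1,\dots,Z_m$, $m\ge2$, be independent copies of a centred Gaussian process observed at $s_1,\dots,s_n$, with precision matrix $Q$. The associated scaled $\chi^2$ process is
$$X_m(s)=\frac1m\sum_{k=1}^m Z_k(s)^2 .$$
Put $\sigma_i=(Z_1(s_i),\dots,Z_m(s_i))$. Given $X_m(s_i)=x_i>0$ for all $i$, the vector $\sigma_i$ lies on the sphere of radius $\sqrt{mx_i}$. The joint density of these vectors is proportional to
$$\exp\Big(-\sum_{i<j}Q_{ij}\,\sigma_i\cdot\sigma_j\Big).$$
If $Q_{ij}\le0$ for $i\ne j$, this is the $O(m)$ ferromagnet with couplings $J_{ij}=-Q_{ij}$.

We shall work with a wider class of models. Write vectors of $\mathbb C^m$ as $h=(h^0,h')$ with $h'\in\mathbb C^{m-1}$, and let $e=(1,0,\dots,0)$. The dot product is bilinear, and $|\cdot|$ is the Hermitian norm.

Let $\mu$ be a nonzero rotation invariant measure on $\mathbb R^m$ such that $\int e^{b|\sigma|^2}d\mu<\infty$ for all $b$. Then
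$$\int e^{h\cdot\sigma}\mu(d\sigma)=F(h\cdot h),$$
where $F$ is entire, has nonnegative Taylor coefficients, and $F(0)>0$. Since $h\cdot\sigma\le\varepsilon|h|^2+|\sigma|^2/(4\varepsilon)$ for real $h$, we also have
$$F(s)\le C_\varepsilon e^{\varepsilon s},\qquad s\ge0,\ \varepsilon>0. \tag{1}$$
The measure $\mu$ has the *Lee–Yang property* if all zeros of $F$ are real and negative. We call $\mu$ *admissible* if $e^{-b|\sigma|^2}\mu(d\sigma)$ has this property for every $b\ge0$.

The two standard single-spin measures are admissible.

- For the uniform measure on a sphere of radius $r$, the Gaussian factor is constant and $F(s)$ is a multiple of ${}_0F_1(;m/2;r^2s/4)$. Its zeros are negative because the Bessel function $J_{m/2-1}$ has only real zeros (Watson, 1944, §15.25).
- For $\exp(-\lambda|\sigma|^4-b|\sigma|^2)\,d\sigma$, with $\lambda>0$ and $b\in\mathbb R$, see Proposition 5.

Take numbers $J_{ij}\ge0$ and real $(m-1)\times(m-1)$ matrices $R_{ij}$ of operator norm at most one. The partition function is
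$$\mathcal Z(h_1,\dots,h_n)=\int\exp\Big\{\sum_{i<j}J_{ij}\big(\sigma_i^0\sigma_j^0+\sigma_i'\cdot R_{ij}\sigma_j'\big)+\sum_i h_i\cdot\sigma_i\Big\}\prod_i\mu_i(d\sigma_i). \tag{2}$$
The isotropic model corresponds to $R_{ij}=I$.

### 2.2 Gaussian representation

By the singular value decomposition, each $R_{ij}$ is a finite convex combination of orthogonal matrices. So the interaction in (2) is a finite sum of *bonds* $J\,\sigma_i\cdot O\sigma_j$, where $J\ge0$ and $O$ is an orthogonal $m\times m$ matrix with $Oe=e$. For each bond,
$$J\,\sigma_i\cdot O\sigma_j=\tfrac J2|\sigma_i+O\sigma_j|^2-\tfrac J2|\sigma_i|^2-\tfrac J2|\sigma_j|^2 .$$
Moreover, if $g$ is a standard Gaussian vector of $\mathbb R^m$,
$$\exp\big\{\tfrac J2|\sigma_i+O\sigma_j|^2\big\}=\mathbb E\exp\big\{\sqrt J\,g\cdot\sigma_i+\sqrt J\,(O^\top g)\cdot\sigma_j\big\}.$$

Give each bond its own independent $g$. Let it contribute $\sqrt J g$ to site $i$ and $\sqrt J O^\top g$ to site $j$, and let $Y_i$ be the sum of the contributions to site $i$. Let $b_i$ be half the sum of the couplings at $i$, and let $F_i$ be the function associated with $e^{-b_i|\sigma|^2}\mu_i$. Fubini's theorem gives
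$$\mathcal Z(h)=\mathbb E\prod_{i=1}^nF_i\big((h_i+Y_i)\cdot(h_i+Y_i)\big). \tag{3}$$

In the isotropic case the $m$ coordinates of $(Y_i)$ are independent copies of one Gaussian process. For real $h$, the arguments in (3) therefore form a shifted $\chi^2$ process.

## 3 A Lee–Yang theorem for $m$ components

Consider the open convex set
$$\Omega=\{h\in\mathbb C^m:\ \operatorname{Re}h^0>|\operatorname{Im}h'|\}.$$
It satisfies $\Omega+\Omega\subset\Omega$, and it is invariant under the orthogonal matrices that fix $e$. In addition,
$$h\cdot h\notin(-\infty,0]\qquad\text{for }h\in\Omega. \tag{4}$$
To see this, write $h^0=a+ib$ and $h'=u+iv$, with $a>|v|$. If $h\cdot h$ is real, then $ab=-u\cdot v$, so $|b|\le|u|$. Hence $h\cdot h=a^2-|v|^2+|u|^2-b^2>0$.

**Theorem.** *Let $m\ge2$, and let $\mu_1,\dots,\mu_n$ be admissible. Then the partition function (2) has no zeros in $\Omega^n$. In particular,*
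$$\mathcal Z(t_1e,\dots,t_ne)\neq0\qquad\text{whenever }\operatorname{Re}t_i>0\text{ for all }i.$$

The main tool is Proposition 4 in the Appendix. It states that if a polynomial $f$ on $\mathbb C^m$ has no zeros in $\Omega$, then neither has
$$h\mapsto\mathbb E f(h+\sqrt J g),\qquad J\ge0. \tag{5}$$

*Proof of the Theorem.* We first show that averaging over one bond preserves the polynomials without zeros in $\Omega^n$. Let $P$ be such a polynomial, and fix $h\in\Omega^n$ and a bond between $i$ and $j$. Choose $\varepsilon>0$ so that $h_i-\varepsilon e$ and $h_j-\varepsilon e$ lie in $\Omega$. The polynomial
$$f(y)=P(\dots,h_i-\varepsilon e+y,\dots,h_j-\varepsilon e+O^\top y,\dots)$$
has no zeros in $\Omega$. Evaluating (5) at $\varepsilon e$ gives
$$\mathbb E\,P(\dots,h_i+\sqrt Jg,\dots,h_j+\sqrt JO^\top g,\dots)\ne0 .$$
The left side is again a polynomial in $h$, so the step can be repeated for every bond.

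By admissibility, (1) and Proposition 1,
$$F_i(s)=F_i(0)\prod_k(1+s/z_{ik}),\qquad z_{ik}>0.$$
Let $F_{i,K}$ be the polynomial obtained by keeping at most $K$ factors, in order. By (4), $\prod_iF_{i,K}(h_i\cdot h_i)$ has no zeros in $\Omega^n$. Averaging over all the bonds shows that the same holds for
$$\mathcal Z_K(h)=\mathbb E\prod_iF_{i,K}\big((h_i+Y_i)\cdot(h_i+Y_i)\big).$$

For $w\in\mathbb C^m$ we have $|F_{i,K}(w\cdot w)|\le F_i(|w|^2)\le C_\varepsilon e^{\varepsilon|w|^2}$. With $\varepsilon$ small, this bound and (3) show that the $\mathcal Z_K$ are locally bounded and converge pointwise to $\mathcal Z$. The convergence is therefore locally uniform. Since $\mathcal Z$ is positive at real points, Hurwitz's theorem completes the proof. ∎

The reason why $m$ plays no role in (5) is the following. As $J$ increases, follow the zero that comes closest to entering $\Omega$. The gradient of the polynomial at that zero selects a Lorentz frame. In this frame, one Gaussian coordinate acts as in de Bruijn's theorem and cannot push the zero inwards. The other $m-1$ coordinates act as ordinary heat flow along the zero set, and heat flow cannot raise a maximum. Each of the $m$ contributions has the right sign separately.

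## 4 Free energy and conditional moments

### 4.1 Analyticity of the free energy

Consider unit spins on $\mathbb Z^d$, with the uniform probability measure and isotropic couplings $J_{ij}=J(i-j)\ge0$, where $\|J\|=\sum_kJ(k)<\infty$. Let $\mathcal Z_\Lambda(t)$ be the partition function in a cube $\Lambda$ with field $te$ at every site. For real $t$ the limit
$$\psi(t)=\lim_{\Lambda\uparrow\mathbb Z^d}|\Lambda|^{-1}\log\mathcal Z_\Lambda(t)$$
exists (Ruelle, 1969).

**Corollary 1.** *For all $m$, $d$ and $J$, the function $\psi$ extends holomorphically to $\operatorname{Re}t>0$.*

*Proof.* By the Theorem, $G_\Lambda=\mathcal Z_\Lambda^{1/|\Lambda|}$ has a holomorphic branch on this half-plane that is positive on the real axis. It satisfies $|G_\Lambda(t)|\le\exp(\|J\|+|t|)$. By Vitali's theorem the $G_\Lambda$ converge locally uniformly. By Hurwitz's theorem the limit has no zeros, and its logarithm extends $\psi$. ∎

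Since $\psi$ is even, the free energy and the magnetization are analytic at every nonzero real field, at every temperature.

### 4.2 Conditional moments

Return to the process $X_m$, and suppose that $Q_{ij}\le0$ for $i\ne j$. Let $L=\sum_i\lambda_iZ_1(s_i)$ with $\lambda_i\ge0$, and condition on $X_m(s_i)=x_i>0$ for all $i$.

**Corollary 2.** *There are positive numbers $z_k=z_k(x)$ such that*
$$\mathbb E[e^{tL}\mid X_m=x]=\prod_k(1+t^2/z_k),\qquad t\in\mathbb C. \tag{6}$$
*Consequently, for every integer $r\ge1$,*
$$\mathbb E[L^{2r}\mid X_m]\le\frac{(2r)!}{2^r\,r!}\,\mathbb E[L^2\mid X_m]^r .$$

*Proof.* The left side of (6) equals $\mathcal Z(t\lambda_1e,\dots,t\lambda_ne)/\mathcal Z(0)$. It has no zeros for $\operatorname{Re}t>0$, by the Theorem and, if some $\lambda_i$ vanish, by Hurwitz's theorem. It is even, and $L$ is conditionally bounded. So it has the form $F(t^2)$ with $F$ as in Proposition 1, which gives (6).

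As in Newman (1975), the coefficient of $t^{2r}$ in (6) is at most $(\sum_k1/z_k)^r/r!$. Since $\sum_k1/z_k=\mathbb E[L^2\mid X_m=x]/2$, the moment bound follows. ∎

## 5 Two examples

**Two sites.** The polynomial $P=(h_1\cdot h_1)(h_2\cdot h_2)$ has no zeros in $\Omega^2$. Apply the bare interaction operator $\exp(J\,\nabla_1\cdot\nabla_2)$, with $J>0$, and set $h_i=t_ie$. The result is
$$(t_1t_2)^2+4J\,t_1t_2+2mJ^2 .$$
For $m\ge3$ this vanishes at non-real values of $t_1t_2$, hence at points with $\operatorname{Re}t_1>0$ and $\operatorname{Re}t_2>0$. So the bare operator does not preserve the zero-free region.

Completing the square as in Section 2.2 gives instead
$$(t_1^2+mJ)(t_2^2+mJ)+4J\,t_1t_2+2mJ^2 .$$
By Proposition 4 this has no such zeros, for any $m$. For instance, on $t_1=t_2=t$ its zeros are $t^2=-J\{m+2\pm\sqrt{2(m+2)}\}<0$.

**A noncentral $\chi^2$ process.** In the setting of Section 4.2, add the mean $\theta a$ to the first Gaussian copy, where $a\ne0$ and $\lambda=Qa$ has nonnegative entries. By (6), the density of $X_m$ satisfies
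$$f_\theta(x)=f_0(x)\,e^{-\theta^2a^\top Qa/2}\prod_k\big(1+\theta^2/z_k(x)\big).$$
The product is not empty, because $L$ is not degenerate. So the log-likelihood is strictly concave in $\theta^2$. It tends to $-\infty$ as $\theta^2\to\infty$, because $L$ is conditionally bounded. The maximum likelihood estimate of $\theta^2$ therefore exists and is unique.

This covers a constant mean with the exponential correlation on the line, the case in which Bevilacqua et al. (2020) give $f_0$ in closed form. Indeed, let $\rho_i$ be the correlation between the $i$th and $(i+1)$th ordered sites, and put $\rho_0=\rho_n=0$. Then $Q$ is tridiagonal, with
$$Q_{i,i+1}=-\frac{\rho_i}{1-\rho_i^2},\qquad \sum_jQ_{ij}=\frac1{1+\rho_{i-1}}+\frac1{1+\rho_i}-1>0 .$$

## 6 Concluding remarks

We have proved the Lee–Yang theorem for $O(m)$ ferromagnets and $|\varphi|^4$ lattice fields with any number of components. There is no restriction on the graph or on the strength of the couplings, and the transverse couplings may be arbitrary matrices dominated in norm by the longitudinal ones.

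One limitation should be noted. The proof needs $e^{-b_i|\sigma|^2}\mu_i$ to have the Lee–Yang property. For $m\le2$, Lieb and Sokal (1981) need this only for $\mu_i$ itself. We have not decided whether their weaker hypothesis suffices for isotropic couplings when $m\ge3$. The first example of Section 5 shows that a proof would have to use more than the location of the zeros of the single-site transforms.

## References

Asano, T. (1970). Theorems on the partition functions of the Heisenberg ferromagnets. *J. Phys. Soc. Japan* 29, 350–359.

Bevilacqua, M., Caamaño-Carrillo, C. and Gaetan, C. (2020). On modeling positive continuous data with spatio-temporal dependence. *Environmetrics* 31; arXiv:1808.03829.

de Bruijn, N. G. (1950). The roots of trigonometric integrals. *Duke Math. J.* 17, 197–226.

Dunlop, F. (1979). Analyticity of the pressure for Heisenberg and plane rotator models. *Commun. Math. Phys.* 69, 81–88.

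Dunlop, F. and Newman, C. M. (1975). Multicomponent field theories and classical rotators. *Commun. Math. Phys.* 44, 223–235.

Fröhlich, J. and Rodriguez, P.-F. (2017). On cluster properties of classical ferromagnets in an external magnetic field. *J. Stat. Phys.* 166, 828–840.

Gårding, L. (1951). Linear hyperbolic partial differential equations with constant coefficients. *Acta Math.* 85, 1–62.

Kac, M. (1974). Comments in *George Pólya: Collected Papers*, Vol. II. MIT Press.

Kozitsky, Yu. (2026). The Lee–Yang property of isotropic vector ferromagnets and lattice fields. Preprint.

Kozitsky, Yu. and Wołowski, L. (2001). Laguerre entire functions and related locally convex spaces. *Complex Variables* 44.

Lee, T. D. and Yang, C. N. (1952). Statistical theory of equations of state and phase transitions. II. *Phys. Rev.* 87, 410–419.

Lieb, E. H. and Sokal, A. D. (1981). A general Lee–Yang theorem for one-component and multicomponent ferromagnets. *Commun. Math. Phys.* 80, 153–179.

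Newman, C. M. (1974). Zeros of the partition function for generalized Ising systems. *Comm. Pure Appl. Math.* 27, 143–159.

Newman, C. M. (1975). Inequalities for Ising models and field theories which obey the Lee–Yang theorem. *Commun. Math. Phys.* 41, 1–9.

Nuij, W. (1968). A note on hyperbolic polynomials. *Math. Scand.* 23, 69–72.

Pólya, G. (1927). Über trigonometrische Integrale mit nur reellen Nullstellen. *J. Reine Angew. Math.* 158, 6–18.

Ruelle, D. (1969). *Statistical Mechanics: Rigorous Results*. Benjamin.

Simon, B. and Griffiths, R. B. (1973). The $(\varphi^4)_2$ field theory as a classical Ising model. *Commun. Math. Phys.* 33, 145–164.

Suzuki, M. and Fisher, M. E. (1971). Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models. *J. Math. Phys.* 12, 235–246.

Watson, G. N. (1944). *A Treatise on the Theory of Bessel Functions*, 2nd ed. Cambridge University Press.

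## Appendix

For $y=(y^0,y')\in\mathbb C^m$ we write $\partial_k=\partial/\partial y^k$ and
$$\Box=\partial_0^2-\sum_{k=1}^{m-1}\partial_k^2 .$$
For $\kappa>0$ we put
$$C_\kappa=\{v\in\mathbb R^m:|v'|<\kappa v^0\},\qquad T_\kappa=\mathbb R^m+iC_\kappa .$$
The homogeneous part of highest degree of a polynomial $P$ is denoted by $\widehat P$.

**Proposition 1.** *Let $F$ be entire, with nonnegative Taylor coefficients, $F(0)>0$, and only real negative zeros. If $F$ satisfies (1), then $F(s)=F(0)\prod_k(1+s/z_k)$, with $z_k>0$ and $\sum_k1/z_k<\infty$.*

*Proof.* Since $|F(s)|\le F(|s|)$, the order of $F$ is at most one. Hadamard's theorem gives
$$F(s)=F(0)e^{\gamma s}\prod_k(1+s/z_k)e^{-s/z_k},$$
with $\gamma$ real. For $s\ge0$,
$$0\le\frac{F'(s)}{F(s)}=\gamma-\sum_k\Big(\frac1{z_k}-\frac1{s+z_k}\Big).$$
Letting $s\to\infty$ gives $\sum_k1/z_k\le\gamma$. So $F(s)=F(0)e^{\gamma's}\prod_k(1+s/z_k)$ with $\gamma'\ge0$, and (1) forces $\gamma'=0$. ∎

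The next statement is due to Gårding (1951). We include the short proof.

**Proposition 2.** *Let $P$ be a polynomial such that $\widehat P$ has no zeros in $C_\kappa$, and let $\beta\in\mathbb R$. Suppose that $P(t,x')\ne0$ whenever $x'$ is real and $\operatorname{Im}t>\beta$. Then $P$ has no zeros in $i\beta e+T_\kappa$.*

*Proof.* Every point of this tube can be written as $x+i(\beta+\eta)e+iw$, with $x$ real, $\eta>0$ and $w\in C_\kappa$. Fix $x$ and $\eta$, and consider
$$s\mapsto P\big(x+i(\beta+\eta)e+sw\big).$$
Its leading coefficient is $\widehat P(w)\ne0$, and it has no real zeros. So its number of zeros in the upper half-plane does not depend on $w\in C_\kappa$. That number is zero for $w=e$. Hence $s=i$ is not a zero. ∎

**Proposition 3.** *Let $\kappa>1$, and let $r$ be a polynomial without zeros in $T_\kappa$. If $r(0)=0$ and $\partial_0r(0)=1$, then $\operatorname{Im}\Box r(0)\le0$.*

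*Proof.* Write $r=\ell+q+\cdots$, with $\ell$ linear, $\ell(e)=1$, and $q$ quadratic. By the implicit function theorem there is a holomorphic function $\lambda$ near $0$ such that
$$r\big(y+\lambda(y)e\big)=0,\qquad\lambda(y)=-\ell(y)+O(|y|^2).$$
Since $r$ has no zeros in $T_\kappa$,
$$\operatorname{Im}\lambda(y)\le0\qquad\text{whenever }\operatorname{Im}y\in C_\kappa\cup\{0\}. \tag{7}$$

Taking $y=sx$ with $x$ real and $s\to0^\pm$ shows that $\ell$ has real coefficients. Taking $y=isv$ with $v\in C_\kappa$ and $s\downarrow0$ shows that $\ell\ge0$ on $C_\kappa$. Thus $\ell(y)=[\nu,y]$, where
$$[u,v]=u^0v^0-u'\cdot v',\qquad\nu=(1,\nu'),\qquad|\nu'|\le1/\kappa<1 .$$

Put $u_0=\nu/[\nu,\nu]^{1/2}$, so that $u_0\in C_\kappa$ and $\ell(u_0)>0$. Complete it to a real basis $u_0,\dots,u_{m-1}$ that is orthogonal for $[\cdot,\cdot]$, with $[u_k,u_k]=-1$ for $k\ge1$. By the Lorentz invariance of $\Box$,
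$$\Box r(0)=2q(u_0)-2\sum_{k\ge1}q(u_k). \tag{8}$$

For $k\ge1$ we have $\ell(u_k)=0$, so $\lambda(su_k)=-s^2q(u_k)+O(s^3)$. Applying (7) with $s$ real gives $\operatorname{Im}q(u_k)\ge0$.

The polynomial $s\mapsto r(su_0)$ has a simple zero at $0$ and no zeros in the upper half-plane. Hence
$$r(su_0)=\ell(u_0)\,s\prod_j(1-s/s_j),\qquad s_j\neq0,\quad\operatorname{Im}s_j\le0 .$$
Therefore $q(u_0)=-\ell(u_0)\sum_j1/s_j$ has nonpositive imaginary part. The claim follows from (8). ∎

**Proposition 4.** *Let $f$ be a polynomial on $\mathbb C^m$ without zeros in $\Omega$, and let $g$ be a standard Gaussian vector of $\mathbb R^m$. For every $c\ge0$, the polynomial $h\mapsto\mathbb Ef(h+\sqrt{2c}\,g)$ has no zeros in $\Omega$.*

*Proof.* The average equals $e^{c\Delta}f$, where $\Delta$ is the Laplacian. The substitution $y=(ih^0,h')$ maps $\Omega$ onto $T_1$ and turns $\Delta$ into $-\Box$. So we must show that if a polynomial $p$ has no zeros in $T_1$, then neither has $e^{-c\Box}p$. Let $d$ be the degree of $p$. We may assume $d\ge1$.

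*Step 1: reduction to a regular case.* The polynomial $\widehat p(y)=\lim_{\rho\to\infty}\rho^{-d}p(\rho y)$ has no zeros in $T_1$, by Hurwitz's theorem. By homogeneity it has none in $C_1$ or in $-T_1$. In particular, for real $x'$ all zeros of $t\mapsto\widehat p(t,x')$ are real.

Choose $0<a<1$ and $1<\kappa<1/a$. Following Nuij (1968), put
$$P(y)=\prod_{k=1}^{m-1}\big(1+\varepsilon y^k\partial_0\big)^d\;p(y^0,ay').$$
The operators $y^k\partial_0$ preserve the space of homogeneous polynomials of each degree. We claim that, for small $\varepsilon>0$, the polynomial $P$ has degree $d$ and satisfies:

- **(a)** $\widehat P$ has no zeros in $C_\kappa$;
- **(b)** for real $x'$, all zeros of $t\mapsto P(t,x')$ satisfy $\operatorname{Im}t\le0$;
- **(c)** for real $x'\ne0$, all zeros of $t\mapsto\widehat P(t,x')$ are real and simple.

Property (a) holds by continuity in $\varepsilon$, because $\widehat p(v^0,av')$ does not vanish on the compact set $\{v^0=1,\ |v'|\le\kappa\}$.

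For (b) and (c), note that once a real $x'$ is fixed, each factor acts on polynomials in $t$ as $u\mapsto u+\alpha\,du/dt$, with $\alpha$ real. Suppose that $u$ is nonconstant and has no zeros in the upper half-plane. Then $(du/dt)/u$ has negative imaginary part there, so $u+\alpha\,du/dt$ has no zeros there either. This gives (b).

Suppose next that $u$ has only real zeros and that $\alpha\ne0$. The operation lowers the multiplicity of each zero by one. The new zeros solve $(du/dt)/u=-1/\alpha$, and they are real and simple. If $x'\ne0$, at least $d$ of the factors have $\alpha\neq0$. This gives (c).

It is enough to prove that $P_c=e^{-c\Box}P$ has no zeros in $T_1$. Indeed, we can then let $\varepsilon\to0$ and $a\to1$ and apply Hurwitz's theorem. The limit $e^{-c\Box}p$ is not identically zero, since its part of degree $d$ is $\widehat p$.

Note that $P_c-P$ has degree at most $d-2$, so $\widehat{P_c}=\widehat P$. Fix $c_1>0$ and $\eta>0$. We shall prove that
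$$\operatorname{Im}t<\eta(1+c)\qquad\text{whenever }0\le c\le c_1,\ \ x'\in\mathbb R^{m-1},\ \ P_c(t,x')=0 . \tag{9}$$
Letting $\eta\to0$ and applying Proposition 2 with $\beta=0$ then finishes the proof.

*Step 2: large $x'$.* Write $x'=\rho\omega$ with $|\omega|=1$, and $t=\rho\tau$. Consider the polynomials in $\tau$
$$\rho^{-d}P_c(\rho\tau,\rho\omega)\qquad\text{and}\qquad\rho^{-d}P(\rho\tau,\rho\omega).$$
Both have leading coefficient $\widehat P(e)$, and both converge to $\widehat P(\tau,\omega)$ as $\rho\to\infty$. Their coefficients differ by $O(\rho^{-2})$, uniformly in $\omega$ and $c\le c_1$.

By (c) and the compactness of the sphere, the zeros are uniformly Lipschitz functions of the coefficients near these limits. Hence the zeros of $P_c(\cdot,x')$ lie within $O(\rho^{-1})$ of those of $P(\cdot,x')$. By (b), there is $\rho_0$ such that (9) holds for $|x'|\ge\rho_0$.

*Step 3: first contact.* Suppose that (9) fails. The zeros depend continuously on $(c,x')$, and (9) holds at $c=0$. By Step 2 there is a first time $c_0\in(0,c_1]$ at which it fails. Thus there is a point $y_0=(t_0,x_0')$, with $x_0'$ real, such that
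$$P_{c_0}(y_0)=0,\qquad\operatorname{Im}t_0=\beta:=\eta(1+c_0).$$
Moreover, for all $c\le c_0$ and all real $x'$, the zeros of $P_c(\cdot,x')$ satisfy $\operatorname{Im}t\le\eta(1+c)$. By (a) and Proposition 2, $P_{c_0}$ has no zeros in $i\beta e+T_\kappa=y_0+T_\kappa$.

Let $k\le d$ be the multiplicity of $t_0$ as a zero of $P_{c_0}(\cdot,x_0')$, and put $U_c=\partial_0^{k-1}P_c$. Then $\partial U_c/\partial c=-\Box U_c$, and $t_0$ is a simple zero of $U_{c_0}(\cdot,x_0')$. Along every line in direction $e$, the polynomial $P_c$ has degree exactly $d$. The Gauss–Lucas theorem on these lines gives two facts:

- **(i)** for $c\le c_0$, the zeros of $U_c(\cdot,x_0')$ satisfy $\operatorname{Im}t\le\eta(1+c)$;
- **(ii)** $U_{c_0}$ has no zeros in $y_0+T_\kappa$.

Let $t(c)$ be the differentiable branch of zeros of $U_c(\cdot,x_0')$ with $t(c_0)=t_0$. By (i) and the equality at $c_0$,
$$\operatorname{Im}\frac{dt}{dc}(c_0)\ge\eta>0 .$$
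By (ii), Proposition 3 applies to $r(y)=U_{c_0}(y_0+y)/\partial_0U_{c_0}(y_0)$. Implicit differentiation gives
$$\frac{dt}{dc}(c_0)=\frac{\Box U_{c_0}(y_0)}{\partial_0U_{c_0}(y_0)}=\Box r(0),$$
whose imaginary part is at most zero. This contradiction proves (9). ∎

The last statement concerns a single site and is not new (compare Lieb and Sokal, 1981; Kozitsky and Wołowski, 2001). We give a proof for completeness.

**Proposition 5.** *For $\lambda>0$ and $b\in\mathbb R$, the measure $\exp(-\lambda|\sigma|^4-b|\sigma|^2)\,d\sigma$ on $\mathbb R^m$ has the Lee–Yang property. Since $b$ is arbitrary, it is admissible.*

*Proof.* Let $a,\beta>0$, and let $F_k$ be the function associated with $(1+a|\sigma|^2)^ke^{-\beta|\sigma|^2}d\sigma$. Multiplication by $|\sigma|^2$ corresponds to the Laplacian in $h$, so
$$F_{k+1}=F_k+a\,(4sF_k''+2mF_k').$$
Therefore $F_k(s)=p_k(s)e^{s/(4\beta)}$, where $p_k$ has degree $k$ and positive coefficients.

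We show by induction that $p_k$ has $k$ simple negative zeros. Suppose this holds for $k$. Since $F_k\to0$ at $-\infty$, Rolle's theorem gives critical points $0>s_1>\dots>s_k$ at which $F_k$ has sign $(-1)^j$, $j=1,\dots,k$. Because $(F_k'/F_k)'<0$, we have $F_k''F_k<0$ at these points. Hence
$$F_{k+1}(s_j)=F_k(s_j)+4as_jF_k''(s_j)$$
also has sign $(-1)^j$. In addition, $p_{k+1}(0)>0$, and $p_{k+1}$ has sign $(-1)^{k+1}$ near $-\infty$. So $p_{k+1}$ has $k+1$ simple negative zeros.

Now take $a=\sqrt{2\lambda/k}$ and $\beta=ka+b$, which is positive for large $k$. With $u=|\sigma|^2$, the logarithm of the density equals
$$-bu-2\lambda u^2\int_0^1\frac{w\,dw}{1+auw}.$$
As $k\to\infty$ this decreases to $-bu-\lambda u^2$. By dominated convergence the associated functions converge locally uniformly. Hurwitz's theorem on $\mathbb C\setminus(-\infty,0]$ gives the result. ∎
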